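\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Hn}{\mathbb H^n}
\newcommand{\db}{\bar\partial}
\newcommand{\dbs}{\bar\partial^*}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title[Embedding of continuous CR structures]{The embedding theorem for compact CR manifolds with continuous CR structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a compact strongly pseudo-convex CR manifold of dimension at least five embeds in some $\C^N$ when its CR structure is only continuous and satisfies a weak form of the integrability condition.
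\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the smoothness needed in Boutet de Monvel's embedding theorem. A strongly pseudo-convex CR structure consists of a contact distribution and a compatible complex structure on it. We show that, on a compact manifold of dimension at least five, the complex structure need only be continuous, provided that its integrability is suitably interpreted.

\subsection{Background}
Boutet de Monvel \cite{BM} proved that a compact strongly pseudo-convex CR manifold of class $C^\infty$ and dimension $2n+1\ge5$ embeds in some $\C^N$ by CR functions. In particular it is locally a hypersurface in $\C^{n+1}$. The theorem fails in dimension three \cite{R}.

\smallskip
$\bullet$ For complex structures the question of smoothness has been studied in some detail. In one variable the Beltrami equation can be solved with measurable coefficients \cite{AB}. In several variables Hill and Taylor \cite{HT} proved the Newlander--Nirenberg theorem for structures in $C^r\cap H^{s,p}$, where $r>0$, $r+s>1$, and $sp$ exceeds the real dimension. This includes the H\"older classes $C^\alpha$ with $\alpha>1/2$.

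\smallskip
$\bullet$ For CR structures the known thresholds are much higher. Local embeddings of smooth structures in dimension at least seven are due to Kuranishi \cite{Ku} and Akahori \cite{Ak}. Finite smoothness was treated in \cite{W} and \cite{MM}. The lowest threshold that we know of is that of Gong and Webster \cite{GW}, who require class $C^m$ with $m>3$ and raise the question of lowering it. Three difficulties appear if one tries to approach the regularity of the complex case.

{\em (a)}\quad The equations are overdetermined, and their compatibility condition involves derivatives of the coefficients. It is destroyed both by smoothing and by cutting off.

{\em (b)}\quad CR functions have no interior regularity, even for the standard structure. An approximation on one ball therefore says nothing about smaller balls.

{\em (c)}\quad The solutions need not be differentiable, so injectivity cannot come from the inverse function theorem.

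\subsection{Main result}\label{SS:main}
Let $M$ be a smooth compact connected manifold of dimension $2n+1$, with a smooth contact distribution $H=\ker\theta$ and a Carnot--Carath\'eodory distance $d$. By a {\em structure} we mean a continuous subbundle $L\subset\C\otimes H$ of rank $n$ on which $d\theta$ vanishes and the Levi form $i\,d\theta(X,\bar X)$ is definite. A smooth structure has the Nijenhuis tensor $(X,Y)\mapsto[X,Y]\bmod L$.

We call $L$ {\em weakly integrable} if there is an $s>1$ such that, near each point, $L$ is a uniform limit of smooth structures whose Nijenhuis tensors tend to zero in $L^s$. The approximating structures need not be integrable. The condition holds for integrable structures of class $C^\alpha$ with $\alpha>1/2$, and for continuous integrable structures with horizontal derivatives in $L^s$ (Proposition \ref{P:weak}).

Put $Du=du|_L$. A {\em CR function} is a continuous function with horizontal derivatives in $L^p$, for some $p>2n+2$, such that $Du=0$ almost everywhere. Our result is as follows.

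\smallskip
{\em If $n\ge2$ and $L$ is continuous and weakly integrable, then finitely many CR functions give a bi-H\"older embedding of $M$ in $\C^N$. If $L$ is Dini continuous, then near each point $n+1$ CR functions embed $M$ as a topological hypersurface in $\C^{n+1}$.}
\smallskip

The precise estimates are in Theorems \ref{T:main} and \ref{T:dini}. The proof has four steps.

\smallskip
{\em Step 1: A local parametrix.}\quad In a Darboux chart, $Du=0$ is the Beltrami system $\db u=\mu\,\partial u$ of Kor\'anyi and Reimann \cite{KR}, with $\mu$ small. We solve a determined part of it by a Neumann series, as in \cite{AB}. The remaining error satisfies a first order system in which no derivative of $\mu$ occurs, and so it gains a derivative. The use of integrability to obtain a contraction for the error has a counterpart on K\"ahler manifolds in Liu and Zhu \cite{LZ}.

{\em Step 2: CR functions at all scales.}\quad We single out the functions of the form $\dbs V$, where $V$ has two horizontal derivatives. Within this class the Beltrami system does have interior regularity. An iteration of Campanato's type \cite{Ca} then shows that a family of solutions which is close to the CR polynomials of weight two on one ball reproduces them on all smaller balls. Such a family is injective.

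{\em Step 3: The global equation.}\quad The local parametrices patch together with a compact error, so $D$ has closed range. We arrange that, near a prescribed point, the solutions lie in the class of Step 2.

{\em Step 4: The embedding.}\quad As in \cite{BM}, we correct approximate solutions concentrated near a point. Step 2 applies to the corrected functions.

\subsection{Organization of the paper}
Part I (Sections \ref{S:prelim}--\ref{S:scales}) takes place on the Heisenberg group and contains Steps 1 and 2. In Part II, Section \ref{S:global} proves the main theorems. Section \ref{S:rough} extends them to CR structures of class $C^{1,\alpha}$, $\alpha>0$, whose contact distribution is not smooth.

\section*{Part I: The Beltrami system on the Heisenberg group}
Throughout, $n\ge2$ and $Q=2n+2$. We fix $s>1$, and $p>Q$ so large that $1/q=1/p+1/s$ defines an exponent $q>1$.

\section{Preliminaries}\label{S:prelim}
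\subsection{Notation}
Let $\Hn=\C^n\times\mathbb R$, with product $(z,t)(z',t')=(z+z',t+t'+2\Im z\cdot\bar z')$ and dilations $r(z,t)=(rz,r^2t)$. Put $|(z,t)|=(|z|^4+t^2)^{1/4}$ and $d(x,y)=|x^{-1}y|$. The balls of this metric are denoted by $B(x,r)$, and $B_r=B(0,r)$. The variables $z_j,\bar z_j$ have weight one and $t$ has weight two.

The left-invariant fields $Z_j=\partial_{z_j}+i\bar z_j\partial_t$ commute with each other, and $[Z_j,\bar Z_k]=-2i\delta_{jk}\partial_t$. We write $\nabla$ for the list of all $Z_j,\bar Z_j$, and $S^p_k$ for the space of functions with $\nabla^ju\in L^p$ for $0\le j\le k$. Locally, $S^p_1$ embeds compactly in $L^p$, and its elements are H\"older continuous of order $1-Q/p$ with respect to $d$ \cite{F}. We also use the Poincar\'e inequality for $\nabla$ \cite{J}.

A {\em form} is an $n$-tuple $V=(V_j)$ of functions. Put
\begin{gather*}
\partial u=(Z_ju),\qquad\db u=(\bar Z_ju),\qquad\dbs V=-\sum_jZ_jV_j,\\
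(\db V)_{jk}=\bar Z_jV_k-\bar Z_kV_j,\qquad(\dbs\db V)_k=-\sum_jZ_j(\db V)_{jk}.
\end{gather*}
Then $\db\db=0$ and $\dbs\dbs=0$.

\subsection{The Green operator}
The operator $\Box=\db\dbs+\dbs\db$ acts on each component of a form as the operator $\mathcal L_{n-2}$ of Folland and Stein. Since $n\ge2$, it has a fundamental solution which is homogeneous of degree $-2n$ and smooth off the origin. Let $G$ be the corresponding convolution operator. We need the following facts from \cite{FS} and \cite{F}.

\smallskip
(G1)\quad $\Box G=G\Box=I$ on compactly supported distributions.

(G2)\quad If $X,Y$ are among the $Z_j,\bar Z_j$, then $XYG$ and $XGY$ are bounded on $L^p(\Hn)$ and on $L^q(\Hn)$.

(G3)\quad For any bounded open sets $U,U'$ and $k\ge0$, $G$ maps the elements of $S^p_k$ supported in $U$ boundedly into $S^p_{k+2}(U')$.
\smallskip

In particular $\cB=\partial\dbs G$ is bounded on $L^p$. It commutes with left translations.

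\subsection{Weak integrability}
Let $L$ be a structure on $M$ and $x\in M$. Take a Darboux chart that sends $x$ to $0\in\Hn$. After a linear symplectic change of $z$, and possibly the map $(z,t)\mapsto(\bar z,-t)$, the bundle $L$ is spanned near $0$ by
$$L_j=\bar Z_j-\sum_k\mu_{jk}Z_k,$$
where $\mu$ is continuous and $\mu(0)=0$. The vanishing of $d\theta$ on $L$ means that $\mu$ is symmetric. In this frame $Du=\db u-\mu\,\partial u$, and we write $D_\mu$ when the coefficient has to be specified. For smooth symmetric $\mu$ the $\partial_t$ terms cancel in the bracket, and
\begin{equation}\label{E:bracket}
[L_j,L_k]=\sum_lN_{jkl}Z_l,\qquad N_{jkl}=L_k\mu_{jl}-L_j\mu_{kl}.
\end{equation}
Thus weak integrability says that, locally, $\mu$ is a uniform limit of smooth symmetric matrices $\mu^m$ with $N(\mu^m)\to0$ in $L^s$.

\begin{Prop}\label{P:weak}
A continuous symmetric $\mu$ is weakly integrable in each of the following cases:
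\begin{itemize}
\item[(a)] $\nabla\mu\in L^s_{\rm loc}$ and $N(\mu)=0$ almost everywhere;
\item[(b)] $\mu\in C^\alpha$ with $1/2<\alpha<1$, and $N(\mu)=0$ as a distribution.
\end{itemize}
\end{Prop}
\begin{proof}
Put $f_\tau(x)=\int\varphi_\tau(y)f(y^{-1}x)\,dy$, where $\varphi_\tau$ is a Euclidean mollifier of width $\tau$. This operation commutes with $\nabla$. Hence $N(\mu_\tau)=N(\mu_\tau)-N(\mu)_\tau$ is a sum of terms $\pm\big(a_\tau b_\tau-(ab)_\tau\big)$, with $a$ an entry of $\mu$ and $b$ an entry of $\nabla\mu$.

In case (a), both $a_\tau b_\tau$ and $(ab)_\tau$ tend to $ab$ in $L^s_{\rm loc}$.

In case (b) we argue as in \cite{CET}. Here $ab$ is the Young product of $a\in C^\alpha$ and $b\in C^{\alpha-1}$. It is characterized by the estimate $\langle ab-a(x)b,\phi\rangle=O(\tau^{2\alpha-1})$ for $L^1$-normalized bump functions $\phi$ of width $\tau$ at $x$; see \cite[Section 14]{CZ}. So $(ab)_\tau=ab_\tau+O(\tau^{2\alpha-1})$. Since $a-a_\tau=O(\tau^\alpha)$ and $b_\tau=O(\tau^{\alpha-1})$, we get $N(\mu_\tau)=O(\tau^{2\alpha-1})$.
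\end{proof}

\noindent{\bf Remark A.}\quad Weak integrability implies no modulus of continuity. If $\mu$ is diagonal and its $j$-th entry is any continuous function of $z_j$ of modulus less than one, then smoothing each entry in its own variable gives $N=0$.

\smallskip
Below, $\eps_0=\eps_0(n,p,s)>0$ is chosen so small that the Neumann series and the absorption argument of the next two sections are valid for coefficients bounded by $2\eps_0$.

\section{A local parametrix}\label{S:param}
Let $U\subset\Hn$ be a bounded open set. Suppose that $|\mu|\le\eps_0$ on $U$, and that $\mu^m\to\mu$ uniformly with $N(\mu^m)\to0$ in $L^s(U)$. Fix $\chi,\psi,\rho\in C_c^\infty(U)$ with values in $[0,1]$, such that $\psi=1$ on $\supp\chi$ and $\rho=1$ near $\supp\psi$. For a form $g\in L^p(U)$ define
\begin{equation}\label{E:defR}
h=(I-\rho\mu\cB)^{-1}(\chi g),\qquad V=Gh,\qquad Rg=\psi\,\dbs V.
\end{equation}
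Since $h=\chi g+\rho\mu\cB h$ is supported in $U$, (G3) gives
\begin{equation}\label{E:V}
\|V\|_{S^p_2(U)}\lesssim\|\chi g\|_p .
\end{equation}
So $R$ is bounded from $L^p$ to $S^p_1$.

\begin{Prop}\label{P:param}
The forms $\chi D\phi-DRD\phi$, where $\phi\in C^\infty(U)$ and $\|D\phi\|_{L^p(U)}\le1$, make up a relatively compact subset of $L^p$.
\end{Prop}
\begin{proof}
Let $g=D\phi$, $c=\dbs V$ and $E=\dbs\db V$. Then $\db c=h-E$ and $\partial c=\cB h$. Hence
\begin{equation}\label{E:E}
Dc=\chi g-E\quad\text{near }\supp\psi,\qquad\dbs E=0.
\end{equation}
It follows that $\chi g-DRg=\psi E-c\,D\psi$. The last term is compact in $g$ by \eqref{E:V}. Since $\|\psi E\|_p\lesssim1$, it suffices to prove that
\begin{equation}\label{E:gain}
\|\nabla(\psi E)\|_p\lesssim1.
\end{equation}

We repeat the construction with $\mu^m$ in place of $\mu$, keeping $\phi$ fixed, and mark the resulting objects by $m$. By uniform convergence, $h^m\to h$ in $L^p$, and so $E^m\to E$ in $L^p$.

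The form $h^m$ is smooth. To see this, write its equation as $(I-a\cB)h^m=f$ with $a,f\in C_c^\infty$. For a left translation $\tau$,
$$(I-a\cB)(\tau h^m-h^m)=\tau f-f+(\tau a-a)\,\cB\tau h^m .$$
Taking difference quotients, we find that each right-invariant derivative of $h^m$ lies in $L^p$ and satisfies an equation of the same kind. Repeating the argument, all right-invariant derivatives of $h^m$ lie in $L^p$.

Thus $Y=\psi E^m$ belongs to $C_c^\infty$. By \eqref{E:bracket} and \eqref{E:E},
$$L^m_jY_k-L^m_kY_j=a_{jk}+b_{jk},$$
where
\begin{align*}
a&=D^m\psi\wedge E^m+\psi\,D^m\chi\wedge D^m\phi,\\
b_{jk}&=\psi\sum_lN_{jkl}(\mu^m)\,(\chi Z_l\phi-Z_lc^m).
\end{align*}
Also $\dbs Y=-\sum_j(Z_j\psi)E^m_j$. For large $m$ we therefore have $\|a\|_p+\|\dbs Y\|_p\lesssim1$, with a constant independent of $\phi$. By H\"older's inequality, $\|b\|_q\to0$ as $m\to\infty$.

Now $Y=G\dbs\db Y+G\db\dbs Y$ by (G1), and
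$$(\db Y)_{jk}=a_{jk}+b_{jk}+\sum_l(\mu^m_{jl}Z_lY_k-\mu^m_{kl}Z_lY_j).$$
Put $\cT=\nabla G\dbs$ and $\cT'=\nabla G\db$. We obtain
$$\nabla Y=\Sigma^m(\nabla Y)+\cT a+\cT'\dbs Y+\cT b,$$
where $\Sigma^m$ is $\cT$ composed with multiplication by entries of $\rho\mu^m$. By (G2) and the choice of $\eps_0$, the norm of $\Sigma^m$ is at most $1/2$ on both $L^p$ and $L^q$. Consequently
$$\nabla(\psi E^m)=(I-\Sigma^m)^{-1}(\cT a+\cT'\dbs Y)+(I-\Sigma^m)^{-1}\cT b .$$
The first term is bounded in $L^p$ and the second tends to zero in $L^q$. Passing to a weak limit gives \eqref{E:gain}.
\end{proof}

\section{CR functions at all scales}\label{S:scales}
Integrability plays no role in this section. Functions are taken modulo constants.

\subsection{The class $\cA$}
Let $\cA$ consist of the functions on $B_1$ of the form $u=\text{const}+\dbs V$ with $V\in S^p_2(B_1)$. Let $\|u\|$ be the infimum of $\|V\|_{S^p_2(B_1)}$ over such representations. Then
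\begin{equation}\label{E:osc}
\|\nabla u\|_{L^p(B_1)}+\operatorname*{osc}_{B_{1/2}}u\lesssim\|u\|.
\end{equation}
For $B(y,r)\subset B_1$ put $u_{y,r}(\xi)=u(y\cdot r\xi)$, and let $u_r=u_{0,r}$. If $u=\dbs V$ then $u_{y,r}=\dbs(r^{-1}V_{y,r})$. So $\|u_{y,r}\|\le C_r\|u\|$.

Let $w=t+i|z|^2$. If $z,\bar z,\bar w$ are treated as independent variables, then $Z_1=\partial/\partial z_1$. Integrating in $z_1$, we see that every polynomial is $\dbs$ of a polynomial form. In the same way, if $u$ is holomorphic in $(z,\bar z,\bar w)$ on the polydisc of radius $2$, then
\begin{equation}\label{E:analytic}
\|u\|\lesssim\sup|u|,
\end{equation}
the supremum being taken over that polydisc.

For a constant symmetric matrix $\nu$ with $|\nu|\le\eps_0$, put
$$\zeta_j=z_j+\sum_k\nu_{jk}\bar z_k,\qquad w_\nu=w+i\sum_{j,k}\nu_{jk}\bar z_j\bar z_k .$$
These functions are annihilated by $D_\nu$. Let $\cP_\nu$ be the span of the $\zeta_j$, the $\zeta_j\zeta_k$ ($j\le k$) and $w_\nu$. For $P\in\cP_\nu$ let $|P|$ be the sum of the absolute values of its coefficients in this basis. It is comparable to $\|P\|$.

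The space $\cP_\nu$ is the whole kernel of $D_\nu$ on polynomials of weight at most two. Indeed, after a multiple of $w_\nu$ is subtracted, a solution is independent of $t$, and hence holomorphic in $\zeta$. Since the dimension of the kernel does not depend on $\nu$, every polynomial $P$ of weight at most two satisfies
\begin{equation}\label{E:dist}
\operatorname{dist}(P,\cP_\nu)\lesssim\|D_\nu P\|_{L^p(B_1)},
\end{equation}
uniformly in $\nu$.

\begin{Lem}\label{L:approx}
Let $|\nu|\le\eps_0$, $0<\gamma\le1/8$ and $u\in\cA$. Put $\sigma=\|D_\nu u\|_{L^p(B_1)}$. There is a $P\in\cP_\nu$ with
$$|P|\le C\|u\|+C_\gamma\sigma,\qquad\|(u-P)_\gamma\|\le C\gamma^3\|u\|+C_\gamma\sigma ,$$
where $C$ does not depend on $\gamma$.
\end{Lem}
\begin{proof}
By cutting off a potential of $u$, we may write $u=\dbs V$ on $B_{3/4}$, with $V$ compactly supported in $B_1$ and $\|V\|_{S^p_2}\lesssim\|u\|$. Put $v=\db\dbs GV$. By (G3), $\|v\|_{S^p_2(B_1)}\lesssim\|u\|$. Moreover $\db v=0$, and $\dbs v=\dbs\Box GV=\dbs V$. Setting $\Box_\nu=\Box-\nu\,\partial\dbs$, we therefore have $\Box_\nu v=D_\nu u$ on $B_{3/4}$.

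Let $v'=G(I-1_{B_1}\nu\cB)^{-1}(1_{B_1}D_\nu u)$. Then $\|v'\|_{S^p_2(B_1)}\lesssim\sigma\lesssim\|u\|$, and $v''=v-v'$ satisfies $\Box_\nu v''=0$ on $B_{3/4}$.

By (G1) and (G3), $\|W\|_{S^p_{k+2}}\lesssim\|\Box W\|_{S^p_k}$ for $W\in C_c^\infty(B_1)$. For $k\le7$ the same holds with $\Box_\nu$ in place of $\Box$, since the difference can be absorbed. The mollification used in Proposition \ref{P:weak} commutes with $\Box_\nu$. We apply the estimate, for $k=1,\dots,7$, to nested cut-offs of the mollified $v''$, and then remove the mollification. This bounds $v''$ in $S^p_9(B_{1/2})$, and hence in the Euclidean space $C^4(B_{1/4})$, by $C\|u\|$.

Let $\Pi$ be the part of weight at most three of the Taylor expansion of $v''$ at $0$. Then $(v''-\Pi)_\gamma$ has norm $O(\gamma^4\|u\|)$ in $C^2(B_1)$. The polynomial $P'=\dbs\Pi$ has weight at most two, and
$$\|P'\|\le C\|u\|,\qquad\|(u-P')_\gamma\|\le C\gamma^3\|u\|+C_\gamma\sigma .$$
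By \eqref{E:osc}, a bound of the latter form also holds for $\|D_\nu(P'_\gamma)\|_{L^p(B_1)}$. By \eqref{E:dist} it then holds for $\|(P-P')_\gamma\|$, for some $P\in\cP_\nu$. Finally,
$$\|P-P'\|\lesssim\gamma^{-2}\|(P-P')_\gamma\|\le C\gamma\|u\|+C_\gamma\sigma.\qedhere$$
\end{proof}

\subsection{Frames}
Let $\ell$ be a linear map from $\cP_\nu$ to solutions of $D_\mu u=0$ on $B(y,r)$. We call $\ell$ a {\em $\delta$-frame at $(y,r)$} if
$$\|(\ell P)_{y,r}-P\|\le\delta|P|\qquad\text{for all }P\in\cP_\nu .$$
Let $\Delta P=P_\gamma$. This map multiplies the $\zeta_j$ by $\gamma$ and the other basis elements by $\gamma^2$.

\begin{Lem}\label{L:step}
There are constants $\gamma\in(0,1/8]$ and $C_1$ with the following property. Let $\ell$ be a $\delta$-frame at $(y,r)$, let $|\mu-\nu|\le\omega$ on $B(y,r)$, and suppose that $C_1(\delta+\omega)\le1/2$. Then there is an operator $T$ on $\cP_\nu$, with $\|T\|\le C_1(\delta+\omega)$, such that $\ell(I+T)^{-1}\Delta^{-1}$ is a $(\delta/2+C_1\omega)$-frame at $(y,\gamma r)$.
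\end{Lem}
\begin{proof}
We may assume that $y=0$ and $r=1$. For a basis element $P$ put $e=\ell P-P$. Then $\|e\|\le\delta$, and $D_\nu e=(\mu-\nu)\,\partial(\ell P)$ has norm $O(\omega)$ in $L^p(B_1)$. Let $TP$ be the polynomial that Lemma \ref{L:approx} assigns to $e$, and extend $T$ linearly. Then $\|T\|\le C\delta+C_\gamma\omega$, and for all $P$
$$\|(\ell P)_\gamma-\Delta(I+T)P\|\le(C\gamma^3\delta+C_\gamma\omega)|P| .$$
If $\|T\|\le1/2$, then $|P|\le2\gamma^{-2}|\Delta(I+T)P|$. Choose $\gamma$ with $2C\gamma\le1/2$, and then choose $C_1$ large.
\end{proof}

\subsection{Injectivity}
\begin{Prop}\label{P:inj}
There is a $\delta_*>0$ with the following property. Let $\mu$ be continuous on $\bar B_1$ with $|\mu|\le\delta_*$, and let $\ell$ be a $\delta_*$-frame at $(0,1)$, defined on $\cP_0$.

{\rm(a)} The map $F=(\ell z_j,\ell(z_jz_k),\ell w)$ satisfies, for every $\eta>0$,
$$|F(y)-F(y')|\ge c_\eta\,d(y,y')^{2+\eta},\qquad y,y'\in B_{1/8}.$$

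{\rm(b)} Suppose also that the modulus of continuity $\omega$ of $\mu$ with respect to $d$ satisfies $\sum_{k\ge0}\omega(2^{-k})\le\delta_*$. Then $F'=(\ell z_1,\dots,\ell z_n,\ell w)$ satisfies
$$d(y,y')^2\lesssim|F'(y)-F'(y')|\lesssim d(y,y'),\qquad y,y'\in B_{1/8}.$$
\end{Prop}
\begin{proof}
Fix $y\in B_{1/8}$, and put $\nu=\mu(y)$ and $r_k=\gamma^k/2$. For $P\in\cP_\nu$ let $P^0\in\cP_0$ have the same coefficients. The space $\cP_0$ is invariant under left translations and dilations, so there is a $\tilde P\in\cP_0$ with $\tilde P_{y,1/2}=P^0$. Then $\ell_0P=\ell\tilde P$ defines a $\delta_0$-frame at $(y,r_0)$, with $\delta_0=C\delta_*$.

Lemma \ref{L:step} now gives $\delta_k$-frames $\ell_k=\ell_0\Lambda_k^{-1}$ at $(y,r_k)$, where $\Lambda_0=I$ and
\begin{gather*}
\Lambda_{k+1}=\Delta(I+T_k)\Lambda_k,\qquad\|T_k\|\le C_1(\delta_k+\omega(r_k)),\\
\delta_{k+1}=\tfrac12\delta_k+C_1\omega(r_k).
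\end{gather*}
The lemma applies at each stage, because $\omega\le2\delta_*$ and hence $\delta_k\lesssim\delta_*$. Since $\omega(r_k)\to0$, we have $\|T_k\|\to0$ uniformly in $y$. Therefore
\begin{equation}\label{E:Lambda}
\|\Lambda_k^{-1}\|\le\gamma^{-2k}\prod_{j<k}(1-\|T_j\|)^{-1}\le C_\eta\gamma^{-(2+\eta)k}.
\end{equation}

Given $y'\ne y$ in $B_{1/8}$, choose $k$ so that $y'=y\cdot r_k\xi$ with $\gamma/2\le|\xi|<1/2$. The origin is the only common zero of $\zeta_1,\dots,\zeta_n,w_\nu$. So one of these functions, say $P$, satisfies $|P(\xi)|\ge c_0$, where $c_0>0$ depends only on $n$ and $\gamma$. If $\delta_*$ is small, \eqref{E:osc} shows that $u=\ell_kP$ satisfies
\begin{equation}\label{E:sep}
|u(y')-u(y)|\ge c_0/2 .
\end{equation}
But $u=\ell_0(\Lambda_k^{-1}P)$ is a linear combination of the components of $F$, with coefficients $O(\|\Lambda_k^{-1}\|)$. Since $d(y,y')\approx\gamma^k$, (a) follows from \eqref{E:Lambda}.

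Under the hypothesis of (b) we have $\sum_k\|T_k\|\lesssim\delta_*$. Hence $\|\Lambda_k\|\lesssim\gamma^k$ and $\|\Lambda_k^{-1}\|\lesssim\gamma^{-2k}$. The upper bound in (b) follows from $\ell_0=\ell_k\Lambda_k$ and \eqref{E:osc}.

For the lower bound write $\cP_\nu=\mathcal E\oplus\mathcal Q$, where $\mathcal E$ is spanned by the $\zeta_j$ and $w_\nu$, and $\mathcal Q$ by the $\zeta_j\zeta_k$. The span of the $z_j$ and $w$ is invariant under left translations and dilations. So $\ell_0\mathcal E$ is the span of the components of $F'$.

We claim that $\Lambda_k\mathcal E$ is the graph of a map $\Gamma_k:\mathcal E\to\mathcal Q$ with $\|\Gamma_k\|\lesssim\delta_*$. We have $\Gamma_0=0$. Applying $I+T_k$ to a graph of slope at most one increases the slope by $O(\|T_k\|)$. Applying $\Delta$ replaces $\Gamma\zeta_j$ by $\gamma\Gamma\zeta_j$ and leaves $\Gamma w_\nu$ unchanged, so it does not increase the slope. The claim follows by summation.

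For $\delta_*$ small, \eqref{E:sep} thus holds also for $u=\ell_k(P+\Gamma_kP)$. This function lies in $\ell_0\mathcal E$, and its coefficients with respect to $F'$ are $O(\gamma^{-2k})$. This proves (b).
\end{proof}

\section*{Part II: Compact manifolds}
We return to the manifold $(M,H)$ of Section \ref{SS:main}. On compact subsets of a Darboux chart its Carnot--Carath\'eodory distance is comparable to the distance used in Part I.

\section{The embedding theorem}\label{S:global}
\subsection{Statement of the main results}
\begin{Thm}[Main Theorem]\label{T:main}
Let $\dim M\ge5$, and let $L$ be a continuous, weakly integrable structure on $(M,H)$. For each $\eta>0$ there is a map $F:M\to\C^N$, whose components are CR functions, such that
$$d(x,y)^{2+\eta}\lesssim|F(x)-F(y)|\lesssim d(x,y)^{1-\eta},\qquad x,y\in M .$$
\end{Thm}

\begin{Thm}\label{T:dini}
Suppose in addition that $L$ is Dini continuous. For each point of $M$ there are $n+1$ CR functions on $M$ such that the resulting map $F'$ satisfies
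$$d(x,y)^2\lesssim|F'(x)-F'(y)|\lesssim d(x,y)$$
in a neighborhood of that point.
\end{Thm}

A smooth CR embedding satisfies these estimates with the exponents $2$ and $1$, and with no better ones.

We take $p$ as in Part I, and so large that $Q/p\le\eta$. Both theorems rest on the following proposition, which shows in particular that $D:S^p_1(M)\to L^p(M,L^*)$ has closed range.

\begin{Prop}\label{P:solve}
Fix $x\in M$ and a Darboux chart centered at $x$ with $\mu(0)=0$. There is an $r_*>0$ such that for each $u\in S^p_1(M)$ one can find $c\in S^p_1(M)$ with
$$Dc=Du,\qquad\|c\|_{S^p_1(M)}\lesssim\|Du\|_p,$$
and with $c=\dbs V$ on $B_{r_*}$, where $\|V\|_{S^p_2(B_{r_*})}\lesssim\|Du\|_p$.
\end{Prop}

\subsection{Proof of Theorems \ref{T:main} and \ref{T:dini}}
We assume Proposition \ref{P:solve} for the moment. Fix $x$, work in the chart centered at $x$, and let $0<\delta\le\delta_*$ be small.

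\smallskip
{\em A frame at $x$.}\quad For a basis element $P$ of $\cP_0$ put $f=P\,(1-i\kappa w)^{-2}$, where $\kappa>0$. Then $\db f=0$, and
$$|f(\xi)|\le C_\kappa(1+|\xi|)^{-2},\qquad|\nabla f(\xi)|\le C_\kappa(1+|\xi|)^{-3}.$$
By \eqref{E:analytic} we may fix $\kappa$ so small that $\|f-P\|\le\delta/2$.

Let $\chi$ be a cut-off function in the chart that equals one near $0$, and put $u^r(\xi)=\chi(\xi)f(r^{-1}\xi)$. A change of variables gives
$$r^{1-Q/p}\|Du^r\|_p\lesssim\|(\chi\mu)_r\,\partial f\|_{L^p(\Hn)}+r^{3-Q/p}.$$
Since $\mu(0)=0$ and $\partial f\in L^p$, the right side tends to zero with $r$.

Let $c^r=\dbs V^r$ be given by Proposition \ref{P:solve} for $u^r$. Then $u^r-c^r$ is a CR function on $M$. The rescaled function $(c^r)_r$ equals $\dbs\tilde V$, where $\tilde V=r^{-1}(V^r)_r$. On any fixed ball,
$$\|\nabla^2\tilde V\|_p\lesssim r^{1-Q/p}\|Du^r\|_p\to0 .$$
By two applications of the Poincar\'e inequality, $\tilde V$ differs by $o(1)$ in $S^p_2(B_1)$ from a form with coefficients affine in $z,\bar z$. The operator $\dbs$ sends such a form to a constant. Hence $\|(c^r)_r\|\to0$.

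For small $r$, therefore, $\ell P=u^r-c^r$ defines a $\delta$-frame at $(x,r)$ consisting of global CR functions. We may also assume that $|\mu|\le\delta_*$ on $B_r$. If $L$ is Dini continuous, then for small $r$ the rescaled coefficient $\mu_r$ satisfies the hypothesis of Proposition \ref{P:inj}(b). This proves Theorem \ref{T:dini}. In general, Proposition \ref{P:inj}(a) gives a map $F_x$, with global CR components, such that
\begin{equation}\label{E:local}
|F_x(y)-F_x(y')|\gtrsim d(y,y')^{2+\eta},\qquad y,y'\in B(x,r/8).
\end{equation}

\smallskip
{\em Separation of distant points.}\quad Normalize $v=\ell w$ by $v(x)=0$. By \eqref{E:osc}, $|v_r-w|\lesssim\delta$ on $B_{1/2}$. For $\xi=(z,t)\in B_1$,
$$\Re(-iw+w^2/2)=|z|^2+\tfrac12(t^2-|z|^4)\ge\tfrac12|\xi|^4 .$$
If $\delta$ was chosen small enough, the CR function $g=-iv+v^2/2$ therefore satisfies $\Re g\ge c_1>0$ on $B(x,r/8)\setminus B(x,r/16)$, while $g(x)=0$.

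Let $\chi_1\in C_c^\infty(B(x,r/8))$ equal one on $B(x,r/16)$. Then $D(\chi_1e^{-\lambda g})=e^{-\lambda g}D\chi_1$ tends to zero in $L^p$ as $\lambda\to\infty$. So the correction supplied by Proposition \ref{P:solve} tends to zero uniformly. For large $\lambda$ we obtain a CR function $h_x$ on $M$ with $|h_x|<1/3$ outside $B(x,r/8)$, and $|h_x|>2/3$ on a neighborhood $O_x\subset B(x,r/8)$ of $x$.

\smallskip
{\em Conclusion.}\quad Cover $M$ by finitely many of the sets $O_x$, and let $F$ consist of the corresponding $F_x$ and $h_x$. Let $y\in O_x$ and $y'\in M$. If $y'\in B(x,r/8)$, then \eqref{E:local} applies. Otherwise $|h_x(y)-h_x(y')|\ge1/3$. This gives the lower bound in Theorem \ref{T:main}. The upper bound holds because $F\in S^p_1(M)$ and $Q/p\le\eta$.\qed

\subsection{Proof of Proposition \ref{P:solve}}
Let $\cZ$ be the closure of $D(C^\infty(M))$ in $L^p(M,L^*)$. It contains $D(S^p_1(M))$.

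Since $L$ is continuous and weakly integrable, $M$ is covered by Darboux charts $U_0,\dots,U_J$ in which the hypotheses of Section \ref{S:param} hold. We take $U_0$ to be a small neighborhood of $x$ in the given chart, and the other $U_j$ to be disjoint from a ball $B_{2r_*}$ whose closure lies in $U_0$. Let $\{\chi_j\}$ be a subordinate partition of unity. Define $R_j$ by \eqref{E:defR} with $\chi=\chi_j$, and put $R=\sum R_j$.

The operator $R$ is bounded from $L^p(M,L^*)$ to $S^p_1(M)$. On $B_{r_*}$ we have $\chi_0=1$ and $Rg=R_0g$. So by \eqref{E:V},
\begin{equation}\label{E:near}
Rg=\dbs V\ \text{ on }B_{r_*},\qquad\|V\|_{S^p_2(B_{r_*})}\lesssim\|g\|_p .
\end{equation}
The operator $\cK=I-DR=\sum_j(\chi_j-DR_j)$ maps $\cZ$ into itself. By Proposition \ref{P:param} it is compact on $\cZ$. Hence $DR\cZ=(I-\cK)\cZ$ is closed and has finite codimension in $\cZ$.

The smooth functions on $M$ that agree with a polynomial on $B_{r_*}$ are dense in $C^1(M)$. Their images under $D$ are thus dense in $\cZ$. So there is a finite-dimensional space $\Phi$ of such functions with
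$$\cZ=DR\cZ+D\Phi .$$
By the open mapping theorem, $Du=D(Rg+\phi)$ for some $g\in\cZ$ and $\phi\in\Phi$ with $\|g\|_p+\|\phi\|\lesssim\|Du\|_p$. Put $c=Rg+\phi$. On $B_{r_*}$ the function $\phi$ is $\dbs$ of a polynomial form, which can be chosen to depend linearly on $\phi$. Together with \eqref{E:near}, this proves the proposition.\qed

\smallskip
\noindent{\bf Remark B.}\quad Compactness of $M$ is essential to this argument, and the purely local embedding problem of \cite{GW} is not addressed. Also, without the Dini condition we have not shown that $n+1$ functions suffice near a point. The slopes $\Gamma_k$ in Proposition \ref{P:inj} are then no longer controlled.

\section{The case of a contact distribution of class $C^{1,\alpha}$}\label{S:rough}
For a CR structure of finite smoothness in the usual sense, the distribution $H$ is no smoother than $L$. This case reduces to the previous one.

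\begin{Cor}\label{C:rough}
Let $M$ be a smooth compact manifold of dimension at least five, with an integrable, strongly pseudo-convex CR structure $L$ of class $C^{1,\alpha}$, $0<\alpha<1$. Then there is a bi-H\"older embedding $M\to\C^N$ whose components are annihilated by $L$ in the sense of distributions.
\end{Cor}
\begin{proof}
Let $\theta\in C^{1,\alpha}$ be a contact form for $L$. Mollify it at scale $\tau$ in coordinate patches, and combine the results by a partition of unity. In this proof $\nabla$ denotes the full gradient. The resulting forms satisfy
\begin{gather*}
|\theta_\tau-\theta|\lesssim\tau,\qquad|\nabla(\theta_\tau-\theta)|\lesssim\tau^\alpha,\\
|\partial_\tau\theta_\tau|\lesssim1,\qquad|\nabla\partial_\tau\theta_\tau|+|\nabla^2\theta_\tau|\lesssim\tau^{\alpha-1}.
\end{gather*}
For $\tau\le\tau_0$ they are contact forms; let $H_\tau=\ker\theta_\tau$.

As in Gray's theorem \cite{Gr}, define $X_\tau\in H_\tau$ by $X_\tau\lrcorner\,d\theta_\tau=-\partial_\tau\theta_\tau$ on $H_\tau$. The flow $\Psi_\tau$ of $X_\tau$, started at time $\tau_0$, carries $H_{\tau_0}$ to $H_\tau$. We have $|X_\tau|\lesssim1$ and $|\nabla X_\tau|\lesssim\tau^{\alpha-1}$, which is integrable in $\tau$. So $\Psi_\tau$ converges in $C^1$, as $\tau\to0$, to a $C^1$ diffeomorphism $\Psi$. Then $\Psi^*L$ is a continuous structure on the smooth contact manifold $(M,H_{\tau_0})$. We show that it is weakly integrable.

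Call a family of functions {\em negligible} if it is $O(\tau)$ and its gradient is $O(\tau^\alpha)$. This property is preserved under multiplication by bounded functions with gradient $O(\tau^{\alpha-1})$. Let $L_1,\dots,L_n$ be a local $C^{1,\alpha}$ frame of $L$. Clearly $\theta_\tau(L_j)$ is negligible.

So is $d\theta_\tau(L_j,L_k)$. Indeed, the terms in which the partition of unity is differentiated involve only the mollification errors of $\theta$, which are negligible. Since $d\theta(L_j,L_k)=0$, the remaining terms are sums of smooth multiples of integrals
$$\int\varphi_\tau(x-y)\,a(y)\,(b(x)-b(y))\,dy,\qquad a\in C^\alpha,\ b\in C^{1,\alpha}.$$
Such an integral is $O(\tau)$. Differentiating the mollifier gives $-a\nabla b+O(\tau^\alpha)$, and differentiating $b(x)$ gives $a\nabla b+O(\tau^\alpha)$. So its gradient is $O(\tau^\alpha)$.

Subtract from each $L_j$ a negligible multiple of a fixed transversal field, to obtain $L'_j\in\C\otimes H_\tau$. The matrix $e=(d\theta_\tau(L'_j,L'_k))$ is still negligible. The Levi matrix $(d\theta_\tau(L'_j,\bar L'_k))$ is uniformly invertible and has gradient $O(\tau^{\alpha-1})$. By the implicit function theorem there is a matrix $\beta$, depending smoothly on these two matrices and vanishing when $e=0$, such that $d\theta_\tau$ vanishes on the span of the fields $L'_j+\sum_k\beta_{jk}\bar L'_k$. This $\beta$ is negligible.

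We thus obtain local $C^1$ structures on $H_\tau$ that tend to $L$ in $C^1$. For each fixed $\tau$ we approximate in $C^1$ by a smooth structure $L^\tau$ on $H_\tau$, so that still $L^\tau\to L$ in $C^1$. Since $L$ is integrable, the Nijenhuis tensors of the $L^\tau$ tend to zero uniformly. The Nijenhuis tensor is natural under diffeomorphisms, and the $\Psi_\tau$ and their inverses are bounded in $C^1$. Hence the Nijenhuis tensors of the smooth structures $\Psi_\tau^*L^\tau$ also tend to zero uniformly. These structures converge uniformly to $\Psi^*L$, which is therefore weakly integrable.

Theorem \ref{T:main}, applied on each component of $M$, gives an embedding $F$ for $\Psi^*L$. Approximating $F$ in $S^p_1$ by smooth maps and using the chain rule, we see that $F\circ\Psi^{-1}$ is annihilated by $L$.
\end{proof}

\end{document}
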